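\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\codeg}{\operatorname{codeg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\ones}{\mathbf 1\mathbf 1^{\top}}

\begin{document}

\title{Asymptotic enumeration and Berry-Esseen bounds for triangle-free graphs
up to the phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study triangle-free graphs with $n$ vertices and of the order of $n^{3/2}$
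edges. For all $p=c/\sqrt n$ with $c$ below the first phase transition, we prove
a complete asymptotic expansion for the logarithm of the probability that $G(n,p)$
is triangle-free. We deduce an optimal Berry-Esseen bound and a local limit
theorem for the number of edges of the conditioned graph. This determines the
number of triangle-free graphs with $m$ edges up to a factor $1+o(1)$ in the same
phase, which includes $m\leq0.38\,n^{3/2}$. On the sparse side, such formulas were
known only for $m\leq n^{3/2-\delta}$. The proof uses a multidimensional
regression equation for exchangeable pairs, which we invert repeatedly.
\end{abstract}

\section{Introduction, model and main results}

Let $T(n,m)$ be the number of triangle-free graphs with vertex set
$[n]=\{1,\ldots,n\}$ and $m$ edges. It is an old problem to determine $T(n,m)$,
or the probability that $G(n,p)$ is triangle-free, up to a factor $1+o(1)$.

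For large $m$ the answer comes from bipartite graphs. Following
\cite{EKR,PS}, it is shown in~\cite{OPT} that almost all triangle-free graphs are
bipartite when $m\geq(\sqrt3/4+\delta)n^{3/2}\sqrt{\log n}$. In~\cite{JPP}, an
asymptotic formula is obtained down to a smaller multiple of
$n^{3/2}\sqrt{\log n}$. For small $m$ the answer comes from corrections to a
Poisson approximation. After~\cite{JLR,Wor}, Stark and Wormald~\cite{SW} gave
asymptotic formulas for $p\leq n^{-1/2-\delta}$ and $m\leq n^{3/2-\delta}$, see
also~\cite{MNPS}. The number of terms in these formulas tends to infinity as
$\delta\to0$.

At the critical density $p=c/\sqrt n$, a pair of vertices has a common neighbor
with probability bounded away from $0$ and $1$. Jenssen, Perkins, Potukuchi and
Simkin~\cite{JPPS1} found the logarithm of the probability up to an error
$o(n^{3/2})$ for small $c$, and showed that a phase transition occurs as $c$
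grows. An approximate counting algorithm is given in~\cite{JPPS2}, and large
deviations at critical densities are studied further in~\cite{JPPS3,KP}. As far
as we know, no formula with relative error $o(1)$ was available for any $c>0$.

In this paper, we obtain such a formula for every $c$ below the phase transition.
In fact, we reduce the error in the logarithm from $o(n^{3/2})$ to an arbitrary
negative power of $n$.

Our approach comes from Stein's method for exchangeable pairs~\cite{Ste}. When a
statistic does not satisfy a linear regression equation, one can try to embed it
in a vector that does~\cite{RR}. Dommers and Eichelsbacher~\cite{DE} met this
situation in the inhomogeneous Curie-Weiss model. There, resampling a spin
couples the sum of spins to a weighted sum, the two sums satisfy a triangular
system, and the first row of the inverse matrix isolates the statistic of
interest.

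The same structure is present in triangle-free graphs. Resampling an edge couples
it to the degrees of its endpoints, and these are coupled to the total number of
edges. This gives a triangular system of dimension four. We show that the system
persists when the edge is multiplied by other edge variables, so that the
inversion can be applied to its own error terms. To end the iteration we need to
know that long products have negligible expectation. Proving this in the whole
phase, without knowing where the phase ends, is the second part of the work.

We define the model, state the results and discuss them in the remainder of this
section. Section~\ref{sec-abstract} contains the iteration. We apply it in
Section~\ref{sec-expansion}, and derive the limit theorems and the formula for
$T(n,m)$ in Section~\ref{sec-BE}.

\subsection{The triangle-free random graph}

We write $|G|$ for the number of edges of a graph $G$, $A$ for its adjacency
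matrix, $d_v$ for the degree of $v$, and $\codeg(u,v)$ for the number of common
neighbors of distinct vertices $u$ and $v$.

\begin{definition}[Triangle-free random graph]
For $\lambda>0$, the triangle-free random graph $G$ takes each triangle-free
graph $G_0$ on $[n]$ as its value with probability
$$
\frac{\lambda^{|G_0|}}{Z_n(\lambda)},\qquad\text{where}\qquad
Z_n(\lambda)=\sum_m T(n,m)\lambda^m .
$$
\end{definition}

With $p=\lambda/(1+\lambda)$, this is $G(n,p)$ conditioned to be triangle-free,
and
\begin{equation}\label{eq-prob}
\PP\bigl(G(n,p)\text{ is triangle-free}\bigr)=(1-p)^{\binom n2}Z_n(\lambda).
\end{equation}
Given all other pairs, $uv$ is an edge of $G$ with probability $p$ if
$\codeg(u,v)=0$, and with probability $0$ otherwise. For $\lambda\leq1$ we can
therefore couple
\begin{equation}\label{eq-dom}
G\subseteq G^*\sim G(n,\lambda).
\end{equation}
If the edges were independent with density $q$, the same rule would suggest the
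fixed point equation $q=\lambda e^{-nq^2}$. We define $q$ as its unique solution
and put
\begin{equation}\label{eq-param}
\eps=n^{-1/2},\qquad c=\lambda\sqrt n,\qquad x=x(c)=q\sqrt n,\qquad t=x^2 .
\end{equation}
Thus $c=xe^{x^2}$ and $\lambda/q=e^t$. The result of~\cite{JPPS1} says that, for
small $c$,
\begin{equation}\label{eq-first}
\lim_{n\to\infty}n^{-3/2}\log Z_n(c/\sqrt n)=\phi(c):=\frac x2+\frac{x^3}3 .
\end{equation}
We define the critical value by
$$
c_*=\sup\{c'\geq0:\ \eqref{eq-first}\text{ holds for all }0<c\leq c'\},
\qquad x_*=x(c_*).
$$
Since $\phi$ is analytic, $(0,c_*)$ is the largest initial interval on which the
limit in~\eqref{eq-first} exists and is analytic. As observed in~\cite{JPPS1},
bipartite graphs force a transition. Indeed,
$Z_n(\lambda)\geq(1+\lambda)^{\lfloor n^2/4\rfloor}$ and $\phi(4.35)<4.35/4$, so
that $c_*\leq4.35$.

\subsection{Main results}

Let $\cR$ be the ring of polynomials in $x$, $(1+x^2)^{-1}$ and $(1+2x^2)^{-1}$
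with rational coefficients. All asymptotic statements are for $n\to\infty$,
uniformly in the indicated range of $\lambda$ or $m$.

\begin{theorem}[Expansion of the partition function]\label{thm-Z}
We have $c_*\geq\sqrt2$. There are functions $a_0,a_1,\ldots$ with $a_j(0)=0$
and $a_j'\in\cR$ such that, for every $c_0<c_*$, every $J\geq1$ and
$0<\lambda\leq c_0/\sqrt n$,
\begin{equation}\label{eq-main}
\log Z_n(\lambda)=\sum_{j=0}^{J-1}a_j(x)\,n^{(3-j)/2}+O\bigl(n^{(3-J)/2}\bigr).
\end{equation}
Each $a_j$ is computed by a finite recursion, and
\begin{equation}\label{eq-a01}
a_0(x)=\frac x2+\frac{x^3}3,\qquad
a_1(x)=\frac{x^2}4-\frac{x^4}4+\frac{x^6}{24}-\frac12\log(1+x^2).
\end{equation}
\end{theorem}

\noindent
With $J=4$, this gives the probability~\eqref{eq-prob} up to a factor
$1+O(n^{-1/2})$. By the definition of $c_*$, the statement is false for every
$c_0>c_*$.

Let $\Phi$ and $\varphi$ be the standard normal distribution function and density.

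\begin{theorem}[Berry-Esseen bound and local limit theorem]\label{thm-BE}
Let $c_0<c_*$ and $1/n\leq\lambda\leq c_0/\sqrt n$, and let $\mu$ and $\sigma^2$
be the mean and variance of $|G|$. Then
$\sigma^2=\frac{xn^{3/2}}{2(1+2x^2)}(1+O(\eps))$, and
$$
\sup_{z\in\mathbb R}\Bigl|\PP\Bigl(\frac{|G|-\mu}{\sigma}\leq z\Bigr)-\Phi(z)\Bigr|
+\sup_{m\in\mathbb Z}\Bigl|\sigma\PP(|G|=m)-\varphi\Bigl(\frac{m-\mu}\sigma\Bigr)\Bigr|
=O\Bigl(\frac1\sigma\Bigr).
$$
\end{theorem}

\noindent
For fixed $c$ the rate is $n^{-3/4}$. This is optimal for the Kolmogorov
distance, because $|G|$ is an integer.

\begin{theorem}[Number of triangle-free graphs]\label{thm-count}
There are analytic functions $b_2,b_3$ on $[0,x_*)$ with the following property.
Let $\xi_0<x_*$, $m\geq n$ and $\xi:=2m/n^{3/2}\leq\xi_0$. Then
$$
T(n,m)=\frac{(n^2/2)^m}{m!}\sqrt{1+2\xi^2}\,
\exp\Bigl(-\frac{\xi^3}6n^{3/2}+a_1(\xi)n+b_2(\xi)n^{1/2}+b_3(\xi)+O(\eps)\Bigr).
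$$
The functions $b_2,b_3$ are given in terms of $a_0,\ldots,a_3$ in~\eqref{eq-B}.
\end{theorem}

\noindent
Since $x(\sqrt2)>0.77$, this covers all $n\leq m\leq0.38\,n^{3/2}$. Smaller $m$
are covered by~\cite{Wor,SW}.

We derive Theorem~\ref{thm-Z} from a general statement. Consider integrable
random variables $X_F$ that depend on $n$ and $\lambda$, where each index $F$ has
a size $|F|\in\{0,1,\ldots\}$, and put $M(F)=\E X_F$. A function of $(n,\lambda)$
has an {\it expansion of order $J$} if it equals an element of $\cR[\eps]$ up to
an error $O(\eps^J)$. We write $f\equiv_Jg$ if
$$
f-g=\eps\sum_F\gamma_FM(F)+O(\eps^J)
$$
for a fixed finite sum with coefficients $\gamma_F\in\cR[\eps]$. By a
{\it regression equation} for a random vector $X$ we mean an identity
\begin{equation}\label{eq-regression}
\E[D\mid G]=\Lambda X+R,
\end{equation}
where each coordinate of $D$ is the difference of an integrable exchangeable
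pair, and the matrices $\Lambda$ and $\Lambda^{-1}$ have entries in $\cR$.

\begin{theorem}[Regression to all orders]\label{thm-abstract}
Suppose that $M(F)=O(1)$ for each $F$, and that the following holds for each
$J\geq1$, with implied constants that may depend on $F$.
\begin{enumerate}
\item[(i)] If $|F|=0$, then $M(F)\equiv_J1$.
\item[(ii)] If $|F|\geq1$, then $X_F$ is the first coordinate of a vector
satisfying~\eqref{eq-regression}, where each coordinate of $\E R$ is $\equiv_J$ to
a finite $\cR$-linear combination of the $M(F')$ with $|F'|>|F|$.
\item[(iii)] There is an $L$ such that $M(F)=O(\eps^J)$ whenever $|F|\geq L$.
\end{enumerate}
Then every $M(F)$ has an expansion of every order.
\end{theorem}

\subsection{Discussion}

\paragraph{The coefficients.}
Inserting~\eqref{eq-a01} in~\eqref{eq-prob} and expanding in $p\sqrt n$ gives, at
order $n^{3/2}$,
$$
-\tfrac16n^3p^3+\tfrac14n^4p^5-\tfrac7{12}n^5p^7+\tfrac{27}{16}n^6p^9-\cdots,
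$$
and at order $n$ a series starting with $-\frac38n^4p^6$. These terms agree
with~\cite{SW,MNPS}. All $a_j$ are elementary functions, since they are integrals
of rational functions. We carry out the recursion only for $a_0$ and $a_1$, and do
not display closed forms for $a_2$ and $a_3$.

\paragraph{Origin of the ingredients.}
Theorem~\ref{thm-abstract} iterates identity~(2.1) of~\cite{DE}, taken with a
constant test function. Varying $\lambda$ then gives the moment generating
function of $|G|$ so precisely that Theorem~\ref{thm-BE} follows by Fourier
inversion. Studying a neighborhood in $G$ as a hard-core model is an idea
of~\cite{JPPS1}. Lemma~\ref{lem-occ} is a weighted form of the occupancy argument
of~\cite{DJPR}, see also~\cite{BHK}. The Poincar\'e inequality in
Lemma~\ref{lem-hc}(a) is known~\cite{CCCYZ}, and we include a short proof by the
method of~\cite{BCDP}.

\paragraph{Beyond the transition.}
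We do not determine $c_*$, and we prove nothing for $c\geq c_*$. There one expects
to expand around an edge density that is not constant.

\paragraph{Regular graphs.}
The corresponding problem for triangle-free $d$-regular graphs with
$d=\Omega(n^{1/5})$ is stated as open in~\cite{DG}. Our approach would require a
regression equation for switchings.

\section{Regression to all orders, proof of Theorem~\ref{thm-abstract}}
\label{sec-abstract}

\begin{proof}[Proof of Theorem~\ref{thm-abstract}]
Exchangeability gives $\E D=0$. Let $\ell$ be the first row of $\Lambda^{-1}$.
Multiplying~\eqref{eq-regression} by $\ell$ and taking expectations, we get
\begin{equation}\label{eq-ell}
M(F)=-\ell\,\E R .
\end{equation}
We use induction on $J$. Expansions of order $0$ exist because $M(F)=O(1)$.
Suppose that all $M(F)$ have expansions of order $J-1$. Then every function
$f\equiv_J0$ has an expansion of order $J$.

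We now use downward induction on $|F|$. For $|F|\geq L$, an expansion of order $J$
is given by~(iii). Let $1\leq|F|<L$, and suppose that all indices of larger size
have been treated. By~(ii), every coordinate of $\E R$ has an expansion of order
$J$, and by~\eqref{eq-ell} so does $M(F)$. The case $|F|=0$ follows from~(i).
\end{proof}

Each step refers to finitely many indices, and either lowers $J$ or raises $|F|$
towards $L$. The proof is therefore a finite recursion for the coefficients.

\section{Expansion of the partition function, proof of Theorem~\ref{thm-Z}}
\label{sec-expansion}

Throughout this section we fix $c_0<\max\{\sqrt2,c_*\}$ and $K\geq1$, and assume
that
$$
n^{-K}\leq\lambda\leq c_0/\sqrt n .
$$
Constants may depend on $c_0$, $K$ and the fixed graphs and integers under
consideration. We put $\eta=n^{-1/8}$. The regression equation is derived in
Section~\ref{sec-reg}. In Section~\ref{sec-nbhd} we describe the neighborhood of a
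vertex, and in Section~\ref{sec-errors} we use this to bound the error terms and
finish the proof.

\subsection{Exchangeable pairs and regression equation}\label{sec-reg}

Our indices $F$ are the finite triangle-free graphs, with isolated vertices
allowed, and $|F|$ is the number of edges. Place the vertex set $V$ of $F$ in
$[n]$ by a uniform injection that is independent of $G$. Define
$$
Y_F=\prod_{uv\in F}\Bigl(\frac{A_{uv}}q-(1-A_{uv})\Bigr)
\prod_{uv\in\binom V2\setminus F}(1-A_{uv}),\qquad X_F=\E[Y_F\mid G].
$$
By symmetry, expectations can be computed with any fixed placement. Let
$r(F)=q^{-|F|}\PP(G[V]=F)$. With sums over spanning subgraphs,
\begin{equation}\label{eq-mobius}
M(F)=\sum_{S\subseteq F}(-1)^{|F|-|S|}r(S),\qquad r(F)=\sum_{S\subseteq F}M(S).
\end{equation}
Both quantities are $O(1)$ by~\eqref{eq-dom}.

Consider the event $\mathcal E$ that all edges of $F$ are present and some
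specified non-edges of $F$ are absent. Splitting it according to $G[V]$ and using
$q=x\eps$, we obtain
\begin{equation}\label{eq-relax}
q^{-|F|}\PP(\mathcal E)\equiv_J r(F).
\end{equation}
In particular, adding an isolated vertex changes neither $r(F)$ nor $M(F)$ up to
$\equiv_J$. Since $M(F)=1$ for a single vertex, assumption~(i) of
Theorem~\ref{thm-abstract} holds.

Now mark an edge $uv$ of $F$, and let $k=|V|$. Let $G'$ be obtained from $G$ by
resampling the pair $uv$ from its conditional law given all other pairs. Given the
placement, $(G,G')$ is exchangeable. Put
$$
D_{F,uv}=\frac{1+\lambda}{1+q}\bigl(Y_F(G)-Y_F(G')\bigr).
$$
For distinct vertices $w,w_1,\ldots,w_j\notin V$, define
$$
\zeta_w=\frac{A_{uw}A_{vw}}{q^2}-1,\qquad
Q_j=\E[Y_{F-uv}\,\zeta_{w_1}\cdots\zeta_{w_j}],\qquad
\beta_j=e^t\binom{n-k}jq^{2j}(1-q^2)^{n-k-j}.
$$
We prove in Lemma~\ref{lem-errors}, without using the next lemma, that for each
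fixed $s\geq1$,
\begin{equation}\label{eq-tail}
\sum_{j=s}^{n-k}\beta_j|Q_j|=O(\eta^s).
\end{equation}

\begin{lemma}\label{lem-reg}
Let $F_1=F$. Let $F_2,F_3,F_4$ be obtained by replacing the marked edge $uv$ by a
marked edge $uv'$, $u'v$, $u'v'$, respectively, where primed vertices are new. Let
$X=(X_{F_i})_{i\leq4}$, and let $D$ be the vector of the four corresponding
differences. Then~\eqref{eq-regression} holds with
$$
\Lambda=\begin{pmatrix}1&t&t&0\\0&1+t&0&t\\0&0&1+t&t\\0&0&0&1+2t\end{pmatrix},
$$
and $R$ satisfies assumption~(ii) of Theorem~\ref{thm-abstract}.
\end{lemma}

\begin{proof}
Let $O$ be the indicator of $\codeg(u,v)=0$. Since $A_{uv}O=A_{uv}$, the
conditional mean of $(1+\lambda)(A_{uv}-A'_{uv})$ is $A_{uv}-\lambda(1-A_{uv})O$.
Hence, given $G$ and the placement, the conditional mean of $D_{F,uv}$ is
\begin{equation}\label{eq-drift}
Y_F+Y_{F-uv}-e^t\,O\,Y_{F-uv}.
\end{equation}
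If $Y_{F-uv}\neq0$, then $G[V]\subseteq F-uv$. As $F$ is triangle-free, $u$ and
$v$ then have no common neighbor in $V$, and so
$O=\prod_{w\notin V}(1-q^2-q^2\zeta_w)$. Expanding this product shows that the
expectation of~\eqref{eq-drift} is
\begin{equation}\label{eq-exact}
M(F)+M(F-uv)-\sum_{j=0}^{n-k}(-1)^j\beta_jQ_j .
\end{equation}

By~\eqref{eq-tail}, the terms with $j\geq4J$ contribute $O(\eps^J)$. For fixed
$j$, we have $\beta_j=t^j/j!+O(\eps^2)$, and $\beta_j$ has expansions of all
orders because $q^2=t\eps^2$. Let $\mathcal F_j$ be the set of the $3^j$ graphs
obtained from $F-uv$ by adding $w_1,\ldots,w_j$ and joining each of them to a
nonempty subset of $\{u,v\}$. These graphs are triangle-free. Apply
\eqref{eq-relax} to each term of $Q_j$, and use \eqref{eq-mobius} together with
$ab-1=(a-1)+(b-1)+(a-1)(b-1)$ at each $w_i$. This gives
$$
Q_j\equiv_J\sum_{F'\in\mathcal F_j}M(F').
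$$
The term $j=0$ in~\eqref{eq-exact} cancels $M(F-uv)$. For $j\geq1$, the only
graphs with no more edges than $F$ are the graphs $F^u,F^v\in\mathcal F_1$ in which
$w_1$ is a leaf attached to $u$ or to $v$. Thus~\eqref{eq-exact} is $\equiv_J$ to
\begin{equation}\label{eq-row}
M(F)+tM(F^u)+tM(F^v)
-\sum_{1\leq j<4J}\frac{(-t)^j}{j!}\sum_{F'\in\mathcal F_j:\,|F'|>|F|}M(F').
\end{equation}
Apply this to $F_1,\ldots,F_4$. Up to isolated vertices, the pair $(F^u,F^v)$
becomes $(F_2,F_3)$, $(F_2,F_4)$, $(F_4,F_3)$ and $(F_4,F_4)$, respectively. The
first three terms of~\eqref{eq-row} therefore give the rows of $\Lambda\,\E X$, and
the last term gives the coordinates of $\E R$ up to $\equiv_J$.
\end{proof}

The first row of $\Lambda^{-1}$ is
$$
\ell=\Bigl(1,\ -\frac t{1+t},\ -\frac t{1+t},\ \frac{2t^2}{(1+t)(1+2t)}\Bigr).
$$
It exists for every $t\geq0$. In contrast, repeated substitution in the linear
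terms of~\eqref{eq-row} converges only for $2t<1$, that is, for
$c<\sqrt{e/2}<\sqrt2$.

\subsection{The law of a neighborhood}\label{sec-nbhd}

For a graph $\Gamma$, the hard-core measure $\nu_\Gamma$ gives an independent set
$N$ probability $\lambda^{|N|}/\Xi_\Gamma$, where $\Xi_\Gamma$ is the normalizing
constant. We call $\lambda$ the fugacity and write $P_v=\nu_\Gamma(v\in N)$. Given
$G-v$, the neighborhood of $v$ in $G$ has law $\nu_{G-v}$. The aim of this section
is to show that this law is locally close to a product measure of density $q$.

We say that an event has {\it overwhelming probability} if it fails with
probability at most $\exp(-\Omega(n^{1/10}))$. Let $A^*$ be the adjacency matrix
of $G^*$ in~\eqref{eq-dom}. With overwhelming probability,
\begin{equation}\label{eq-host}
\max_vd_v\leq5\sqrt n,\qquad\max_{u\neq v}\codeg(u,v)\leq n^{1/10},\qquad
\|A^*-\lambda\ones\|\leq n^{2/5}.
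\end{equation}
The first two claims are binomial tail bounds. The third follows from the matrix
Bernstein inequality~\cite{Tro}, which gives
$\PP(\|A^*-\E A^*\|\geq z)\leq2n\exp(-z^2/(2n\lambda+2z/3))$.

We start with two inequalities that hold in all triangle-free graphs.

\begin{lemma}\label{lem-occ}
Let $\Gamma$ be triangle-free with adjacency matrix $A$, and let $\lambda>0$.
\begin{enumerate}
\item[(a)] Give each vertex $v$ its own fugacity $\lambda_v\leq\lambda$, and put
$\tilde P=(1+\lambda)P$. Then $\tilde P_v\geq\lambda_v\exp(-(A\tilde P)_v)$.
\item[(b)] For every positive vector $f$,
$$
(1+\lambda)\log\Xi_\Gamma\geq\Psi(f):=\sum_vf_v\Bigl(1+\log\frac\lambda{f_v}\Bigr)
-\frac12\langle f,Af\rangle .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma(v)$ be the neighborhood of $v$. We have
$P_v=\frac{\lambda_v}{1+\lambda_v}\PP(N\cap\Gamma(v)=\emptyset)$. Given
$N\setminus\Gamma(v)$, the vertices $u\in\Gamma(v)$ are occupied independently,
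with probabilities $p_u\leq\lambda/(1+\lambda)$. Since
$1-p_u\geq e^{-(1+\lambda)p_u}$, Jensen's inequality gives~(a).

For~(b), we may take $f$ to be a maximizer of $\Psi$ over the nonnegative vectors.
It is positive and satisfies $f_v=\lambda e^{-(Af)_v}$. For $0<s\leq1$, consider
the fugacities $\lambda_v(s)=sf_ve^{s(Af)_v}\leq\lambda$, with partition function
$\Xi(s)$. By~(a) and $e^{-z}\geq1-z$,
$$
\tilde P_v\geq sf_v\bigl(1-(A(\tilde P-sf))_v\bigr).
$$
Summing over $v$ gives $\sum_v(\tilde P_v-sf_v)(1+s(Af)_v)\geq0$. Therefore
$$
(1+\lambda)\frac{d}{ds}\log\Xi(s)=\frac1s\sum_v\tilde P_v(1+s(Af)_v)
\geq\sum_vf_v(1+s(Af)_v).
$$
The integral of the right-hand side over $(0,1)$ is
$\sum_vf_v+\frac12\langle f,Af\rangle=\Psi(f)$.
\end{proof}

The next lemma is the only place where the definition of $c_*$ is used. It shows
that~\eqref{eq-first} forces both inequalities above to be nearly tight, and that
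this makes $G$ quasirandom.

\begin{lemma}\label{lem-quasi}
Suppose that $1\leq c\leq c_0<c_*$. For every $\delta>0$, with overwhelming
probability $\|A-q\ones\|\leq\delta\sqrt n$.
\end{lemma}

\begin{proof}
Call an event {\it very unlikely} if its probability is $\exp(-\Omega(n^{3/2}))$.
In this proof $\delta$ is an arbitrary small constant, and $C$ depends only on
$c_0$. By monotonicity, the convergence in~\eqref{eq-first} is locally uniform on
$[0,c_*)$. Note that $c\phi'(c)=x/2$.

{\it Step 1: degrees.} Since $\E e^{s|G|}=Z_n(\lambda e^s)/Z_n(\lambda)$, Markov's
inequality with small $s$ of either sign shows that
$\bigl||G|-xn^{3/2}/2\bigr|>\delta n^{3/2}$ is very unlikely.

Next, add $k=\lfloor\gamma n\rfloor$ new vertices with no edges between them, where
$\gamma>0$ is small. This gives $\E[\Xi_G^k]\leq Z_{n+k}(\lambda)/Z_n(\lambda)$. By
\eqref{eq-first}, the logarithm of this ratio is
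$$
n^{3/2}\bigl((1+\gamma)^{3/2}\phi(c\sqrt{1+\gamma})-\phi(c)+o(1)\bigr)
=\gamma n^{3/2}\bigl(x+x^3/2+O(\gamma)+o(1)\bigr).
$$
Choosing $\gamma$ small in terms of $\delta$, we see that
$\log\Xi_G>\sqrt n(x+x^3/2+\delta)$ is very unlikely.

Apply Lemma~\ref{lem-occ}(b) to $G$ with
$f_v=q(1-\tau\operatorname{sign}(d_v-nq))$ and $\tau=\sqrt\delta\leq1/2$. At the
constant vector $q$, the partial derivatives of $\Psi$ are $q(nq-d_v)$. Taylor's
formula yields
$$
(1+\lambda)\log\Xi_G\geq nq(1+t)-q^2|G|+\tau q^2\sum_v|d_v-nq|-\tau^2(nq+q^2|G|).
$$
Outside the two very unlikely events, the first two terms on the right add up to
at least $\sqrt n(x+x^3/2-C\delta)$, and it follows that
$\sum_v|d_v-nq|\leq C\sqrt\delta\,n^{3/2}$. Since $\delta$ is arbitrary, the event
$$
\mathcal E_\delta=\Bigl\{\sum_v|d_v-nq|>\delta n^{3/2}\Bigr\}
$$
is very unlikely for every $\delta>0$.

{\it Step 2: cuts.} Let $|g_{uv}|\leq1$ and $0\leq s\leq1$. Let $\PP_s$ be the law
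obtained by giving the pair $uv$ the weight $\lambda e^{sg_{uv}}$ instead of
$\lambda$. It is dominated by $G(n,e\lambda)$. By the inequalities of
Cauchy-Schwarz and Jensen, and by~\eqref{eq-dom},
$$
\PP_s(\mathcal E_\delta)\leq\PP(\mathcal E_\delta)^{1/2}\,\E[e^{2s|G|}]^{1/2}e^{s\E|G|}
\leq\PP(\mathcal E_\delta)^{1/2}e^{Csn^{3/2}}.
$$
Hence there is an $s_0\in(0,\delta]$, independent of $g$, such that
$\mathcal E_\delta$ is very unlikely under $\PP_s$ for all $s\leq s_0$. Fix such an
$s$. Then $\E_s|d_v/\sqrt n-x|$ is at most $2\delta$ on average over $v$. Third
moments of $d_v/\sqrt n$ are bounded by domination, so the average of
$\E_s(d_v/\sqrt n-x)^2$ is at most $C\sqrt\delta$. The sum of all codegrees is
$\sum_w\binom{d_w}2$. Thus the average of $\E_s\codeg(u,v)$ over pairs is at most
$t+C\sqrt\delta$.

Put $\omega_{uv}=\PP_s(uv\in G)/q\leq C$. Its average over pairs is at most
$1+C\delta$. Lemma~\ref{lem-occ}(a), applied to the neighborhood of $v$ given
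$G-v$, and Jensen's inequality give
$$
\log\omega_{uv}\geq t-s-\E_s\codeg(u,v)-C\eps .
$$
So the average of $\omega-1-\log\omega$ is at most $C\sqrt\delta$, and the average
of $|\omega-1|$ is at most $C\delta^{1/4}$. For $W=\sum_{u<v}g_{uv}(A_{uv}-q)$ we
conclude that
$$
\frac{d}{ds}\log\E e^{sW}=\E_sW\leq C\delta^{1/4}n^{3/2}\qquad(0\leq s\leq s_0).
$$
Therefore $W>2C\delta^{1/4}n^{3/2}$ is very unlikely, uniformly in $g$. Take
$g_{uv}=(a_ub_v+a_vb_u)/2$ and a union bound over the $4^n$ choices of
$a,b\in\{-1,1\}^n$. With $B=A-q\ones$, we obtain for every $\delta'>0$ that, outside
a very unlikely event,
$$
|\langle a,Bb\rangle|\leq\delta'n^{3/2}\qquad\text{for all }a,b\in[-1,1]^n .
$$

{\it Step 3: eigenvalues.} Write a unit vector as $y=y'+y''$, where $y''$ consists
of the coordinates of absolute value larger than $L/\sqrt n$. Then
$\|y''\|_1\leq\sqrt n/L$. The entries of $B$ are bounded in absolute value by those
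of $A^*+\lambda\ones$, so that~\eqref{eq-host} gives
$\|By''\|_2\leq n^{2/5}+2c_0\sqrt n/L$. Hence
$$
|\langle y,By\rangle|\leq L^2\delta'\sqrt n+2n^{2/5}+4c_0\sqrt n/L .
$$
Choose $L$ large and then $\delta'$ small.
\end{proof}

We now turn spectral information into estimates for the hard-core measure. Call
$v$ {\it free} for $N$ if $v\notin N$ and $N+v$ is independent. Put
$\nabla_vf(N)=f(N+v)-f(N)$ if $v$ is free, and $\nabla_vf(N)=0$ otherwise.

\begin{lemma}\label{lem-hc}
Fix $\delta\in(0,1)$. Let $\Gamma$ have at most $n$ vertices and adjacency matrix
$A$, and suppose that all eigenvalues of $\lambda A$ are at least $\delta-1$.
\begin{enumerate}
\item[(a)] Under $\nu_\Gamma$, every function $f$ satisfies
$\Var f\leq\delta^{-1}\lambda\,\E\sum_v(\nabla_vf)^2$.
\item[(b)] Suppose also that $\Gamma$ is triangle-free, that it satisfies the
degree and codegree bounds in~\eqref{eq-host}, and that all its degrees are
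$d+O(n^{3/10})$ for some $d\geq0$. Define $\rho$ by $\rho=\lambda e^{-d\rho}$. Then
every independent set $U$ of bounded size satisfies
$$
\nu_\Gamma(U\subseteq N)=\rho^{|U|}(1+O(\eta)).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider the generator
$\cL f(N)=\sum_{u\in N}(f(N-u)-f(N))+\lambda\sum_u\nabla_uf(N)$. For any function
$H$,
\begin{equation}\label{eq-mecke}
\E\sum_{u\in N}H(N-u,u)=\lambda\,\E\sum_{u\text{ free}}H(N,u).
\end{equation}
It follows that $\cL$ is self-adjoint, with Dirichlet form
$\mathcal D(f,g)=\lambda\E\sum_v\nabla_vf\,\nabla_vg$. Call $u,v$ compatible if
they are distinct, nonadjacent and both free. In that case put
$\nabla_{uv}f=\nabla_vf(N+u)-\nabla_vf(N)$, which is symmetric in $u,v$. For free
$v$,
\begin{align*}
-\nabla_v\cL f={}&\nabla_vf+\sum_{u\in N}\bigl(\nabla_vf(N)-\nabla_vf(N-u)\bigr)\\
&-\lambda\sum_{u:\,u,v\text{ compatible}}\nabla_{uv}f
+\lambda\bigl(\nabla_vf+(A\nabla f)_v\bigr).
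\end{align*}
Multiply by $\lambda\nabla_vf$, sum over $v$, and apply~\eqref{eq-mecke} to the
second term. We get
$$
\E(\cL f)^2=\mathcal D(f,f)
+\lambda^2\E\Bigl[\sum_{u,v\text{ compatible}}(\nabla_{uv}f)^2
+\|\nabla f\|_2^2+\langle\nabla f,A\nabla f\rangle\Bigr]\geq\delta\,\mathcal D(f,f).
$$
The chain is irreducible, so its spectral gap is at least $\delta$.

(b) Let $Y_v$ be the number of neighbors of $v$ that have no neighbor in $N$. With
$p=\lambda/(1+\lambda)$, conditioning on $N\setminus\Gamma(v)$ gives
$P_v=p\,\E(1-p)^{Y_v}$. Also $p\,\E Y_v=(AP)_v$. We have
$$
|\nabla_wY_v|\leq(A^2)_{vw}\qquad\text{and}\qquad\sum_w(A^2)_{vw}^2=O(n^{11/10}).
$$
By~(a), $\Var(pY_v)=O(n^{-2/5})$. Since $pY_v=O(1)$, it follows that
$P_v=\lambda e^{-(AP)_v}(1+O(n^{-1/5}))$. In particular $P_v$, like $\rho$, is of
order $\lambda$. For $h_v=P_v/\rho-1$ we obtain
\begin{equation}\label{eq-BP}
\log(1+h_v)=-\rho(Ah)_v+O(n^{-1/5}).
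\end{equation}
Both $1$ and $1+h_v$ are at most $\lambda/\rho$, so
$h_v\log(1+h_v)\geq(\rho/\lambda)h_v^2$. On the other hand,
$-\rho\langle h,Ah\rangle\leq(1-\delta)(\rho/\lambda)\|h\|_2^2$. Multiplying
\eqref{eq-BP} by $h_v$ and summing therefore gives $\|h\|_2=O(n^{3/10})$.

Equation~\eqref{eq-BP} also gives $|h_v|\leq C\lambda(A|h|)_v+Cn^{-1/5}$. Using
this twice and then the Cauchy-Schwarz inequality,
$$
|h_v|\leq C\lambda^2(A^2|h|)_v+Cn^{-1/5}\leq Cn^{-1+11/20+3/10}+Cn^{-1/5}=O(\eta).
$$
This proves the claim for $|U|=1$. Conditioning on $u\in N$ amounts to deleting $u$
and its neighbors. This lowers each remaining degree by at most $n^{1/10}$, and it
preserves the eigenvalue bound by interlacing. The claim follows by induction on
$|U|$.
\end{proof}

\begin{proposition}\label{prop-nbhd}
Fix $k$. With overwhelming probability, for all $I\subseteq[n]$ and all independent
sets $U$ of $G-I$ with $|I|,|U|\leq k$,
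\begin{equation}\label{eq-good}
\nu_{G-I}(U\subseteq N)=q^{|U|}(1+O(\eta)).
\end{equation}
\end{proposition}

\begin{proof}
We first claim that there is a $\delta>0$ such that, with overwhelming probability,
all eigenvalues of $\lambda A$ are at least $2\delta-1$. The entries of $A-A^*/2$
have the same absolute values as those of $A^*/2$, so $\|A-A^*/2\|\leq\|A^*\|/2$.
By~\eqref{eq-host}, all eigenvalues of $\lambda A$ are thus at least
$-c^2/2-o(1)$. This proves the claim if $c_0<\sqrt2$ or $c\leq1$. In the remaining
case $c_0<c_*$, and the claim follows from Lemma~\ref{lem-quasi}. The bound passes
to induced subgraphs by interlacing.

Let $\bar d(\Gamma)$ be the mean of $|N|$ under $\nu_\Gamma$. Condition on $G-v$,
and suppose that it satisfies the eigenvalue bound. Lemma~\ref{lem-hc}(a) gives
$\Var|N|\leq C\sqrt n$ at all fugacities $\lambda e^s$ with $|s|$ below a small
constant. This variance is the second derivative in $s$ of the logarithm of the
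partition function. Hence, for such $s$,
$$
\E\bigl[\exp\bigl(s(d_v-\bar d(G-v))\bigr)\,\big|\,G-v\bigr]\leq\exp(Cs^2\sqrt n).
$$
Taking $s=\pm n^{-1/5}/(2C)$ shows that $|d_v-\bar d(G-v)|\leq n^{3/10}$ for all
$v$, with overwhelming probability. Moreover, $\nu_{G-v}$ is $\nu_G$ conditioned on
an event of probability at least $1/2$. The variance bound for $\nu_G$ then gives
$\bar d(G-v)=\bar d(G)+O(n^{1/4})$.

So Lemma~\ref{lem-hc}(b) applies with $d=\bar d(G)$ to $G$ and to every $G-I$.
Summing it over the vertices of $G$ gives $d=n\rho(1+O(\eta))$. Consequently
$$
\log\rho+n\rho^2=\log\lambda+O(\eta)=\log q+nq^2+O(\eta).
$$
Both terms on the left increase with $\rho$, so $\rho=q(1+O(\eta))$.
\end{proof}

\subsection{Bounds on error terms}\label{sec-errors}

The error $\eta$ in Proposition~\ref{prop-nbhd} is large compared with the
precision we need. However, the errors for different vertices multiply.

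\begin{lemma}\label{lem-errors}
Fix $s\geq1$. Then~\eqref{eq-tail} holds, and $M(F)=O(\eta^s)$ for every $F$ with
$|F|\geq s^4$.
\end{lemma}

\begin{proof}
Let $I$ be a set of $s$ vertices, and condition on $\Gamma=G-I$. Write $S=G[I]$,
and let $N_w$ be the set of neighbors of $w\in I$ outside $I$. The conditional
probability of $(S,(N_w)_{w\in I})$, for triangle-free $S$, is proportional to
$$
\lambda^{|S|}\prod_{w\in I}\nu_\Gamma(N_w)
\prod_{ww'\in S}\mathbf 1\{N_w\cap N_{w'}=\emptyset\}.
$$
The normalizing sum is at least $1$, as the empty graph $S$ shows. Let
$f_w=f_w(N_w)$ be functions with $\nu_\Gamma(|f_w|)=O(1)$ and
$\nu_\Gamma(f_w)=O(\eta)$. For a fixed graph $S_0$, at least $s-2|S_0|$ vertices
are isolated in $S_0$, and the sums over their sets $N_w$ factor out. Since
$\lambda=O(\eta^2)$,
\begin{equation}\label{eq-decouple}
\E\Bigl[\mathbf 1\{S=S_0\}\prod_{w\in I}f_w\,\Big|\,\Gamma\Bigr]
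=O\bigl(\lambda^{|S_0|}\eta^{s-2|S_0|}\bigr)=O(\eta^s).
\end{equation}
Call $\Gamma$ good if it satisfies~\eqref{eq-good} for all independent sets $U$ with
$|U|\leq|V|$.

Suppose that $|F|\geq s^4$. Then $F$ has at least $s^2$ non-isolated vertices.
Since $F$ is triangle-free, $s$ of them form an independent set $I$: take part of a
large neighborhood, or otherwise choose them greedily. We have
$$
Y_F=Y_{F-I}\,\mathbf 1\{S\text{ is empty}\}\prod_{w\in I}f_w,
$$
where $f_w$ collects the factors of $Y_F$ for the pairs between $w$ and
$V\setminus I$. Let $U_w\neq\emptyset$ be the neighborhood of $w$ in $F$. If
$Y_{F-I}\neq0$, then $U_w$ is independent in $\Gamma$. We always have
$\nu_\Gamma(U\subseteq N)\leq\lambda^{|U|}$. Hence $\nu_\Gamma(|f_w|)=O(1)$ and,
for good $\Gamma$,
$$
\nu_\Gamma(f_w)=\sum_{U\subseteq U_w}(-1)^{|U_w|-|U|}q^{-|U|}\nu_\Gamma(N\cap V=U)
=O(\eta).
$$
As $\E|Y_{F-I}|=O(1)$, the good $\Gamma$ contribute $O(\eta^s)$ to $M(F)$ by
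\eqref{eq-decouple}. The other $\Gamma$ contribute at most
$q^{-|F|}\exp(-\Omega(n^{1/10}))$, which is negligible since $\lambda\geq n^{-K}$.

For~\eqref{eq-tail}, note that $\beta_j\leq e^tt^j/j!$, and that $|Q_j|\leq C^{j+1}$
by~\eqref{eq-dom}. So the terms with $j>\log n$ contribute less than any power of
$1/n$. For $s\leq j\leq\log n$, take $I=\{w_1,\ldots,w_s\}$ and $f_w=\zeta_w$. The
remaining factor $H=Y_{F-uv}\prod_{i>s}\zeta_{w_i}$ is a function of $\Gamma$, and
$\E|H|\leq C^{j+1}$. If $H\neq0$, then $uv$ is not an edge, so
$\nu_\Gamma(\zeta_w)=O(\eta)$ for good $\Gamma$. The integrand of $Q_j$ is bounded
by $q^{-|F|-2j}\leq\exp(C\log^2n)$, so the other $\Gamma$ are again negligible.
Summing~\eqref{eq-decouple} over $S_0$ gives $|Q_j|\leq C^{j+1}\eta^s$, and
\eqref{eq-tail} follows.
\end{proof}

Lemma~\ref{lem-errors} with $s=4J$ gives assumption~(iii) of
Theorem~\ref{thm-abstract}. Hence every $M(F)$, and every $r(F)$, has expansions of
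all orders. Letting $n\to\infty$ with $x$ fixed shows that the coefficients do not
depend on $K$ or $c_0$. We compute the first two.

\begin{lemma}\label{lem-second}
Let $F$ have $k$ vertices and $\pi(F)$ paths with two edges. For fixed $x>0$, we
have $r(F)=1+qr_1(F)+O(\eps^2)$, where
\begin{equation}\label{eq-r1}
r_1(F)=\alpha|F|+\alpha'\pi(F)-\binom k2,\qquad\alpha'=\frac t{1+t},\qquad
\alpha=\frac{2t-t^2/2+\alpha'(t^2-t)}{1+2t}.
\end{equation}
\end{lemma}

\begin{proof}
The leading term is $1$ by~\eqref{eq-mobius} and Lemma~\ref{lem-errors} with $s=1$.
Let $r_1$ denote the true next coefficient. It vanishes for a single vertex.
Summing over the possible neighborhoods of a new vertex shows that adding an
isolated vertex lowers $r_1(F)$ by $k$.

Let $uv$ be an edge of $F$, and let $F^{(i)}$ be $F-uv$ with $i$ new common
neighbors of $u$ and $v$. With degrees taken in $F$, there are $i(k-d_u-d_v)$ ways
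to add one more edge at a new vertex without creating a triangle. Put
$$
p_F(i)=r_1(F^{(i)})+i(k-d_u-d_v).
$$
The expression~\eqref{eq-exact} is zero. Sum this identity over the spanning
subgraphs of $F$ that contain $uv$, use~\eqref{eq-tail}, and compare the terms of
order $q$. With $\Delta$ the forward difference in $i$, we get
\begin{equation}\label{eq-order1}
r_1(F)=\sum_{j\geq0}\frac{(-t)^j}{j!}\Delta^jp_F(0),
\end{equation}
where only finitely many terms are nonzero.

By Lemma~\ref{lem-errors}, the alternating sums of $r_1$, formed as
in~\eqref{eq-mobius}, vanish for all sufficiently large $|F|$. The equations above
have only one solution with this property. Indeed, the alternating sums of the
difference of two solutions ignore isolated vertices, and they make
\eqref{eq-row} exactly zero for large $J$. Inverting $\Lambda$ and using downward
induction on $|F|$ shows that they all vanish.

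It remains to check~\eqref{eq-r1}. Its alternating sums vanish for $|F|\geq3$, and
it has the required behavior for isolated vertices. With $a=d_u+d_v-2$, it gives
$$
p_F(i)-r_1(F)=\alpha(2i-1)+\alpha'\Bigl((i-1)a+i+2\binom i2\Bigr)-\binom i2-i(a+2).
$$
The sum in~\eqref{eq-order1} replaces $i$ by $-t$ and $\binom i2$ by $t^2/2$. Thus
\eqref{eq-order1} reads
$$
-\alpha(1+2t)+\alpha'\bigl(t^2-t-(1+t)a\bigr)-t^2/2+t(a+2)=0,
$$
and this holds for all $a$ by the choice of $\alpha$ and $\alpha'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-Z}]
Let $K_2$ be a single edge. Then $\E|G|=\binom n2q\,r(K_2)$, so there are
$\varrho_j\in\cR$ such that
\begin{equation}\label{eq-mean}
\E|G|=\frac{xn^{3/2}}2\Bigl(\sum_{j<J}\varrho_j(x)\eps^j+O(\eps^J)\Bigr).
\end{equation}
By Lemma~\ref{lem-second}, $\varrho_0=1$ and $\varrho_1=x(\alpha-1)$. We have
$d\log Z_n=\E|G|\,d\log\lambda$ and $d\log\lambda=(1+2x^2)\,dx/x$. Define
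$$
a_j(x)=\frac12\int_0^x(1+2y^2)\varrho_j(y)\,dy .
$$
Take $K=J$ and integrate~\eqref{eq-mean}. The range $\lambda<n^{-J}$ corresponds to
$x\leq\eps^J$. Since $r(K_2)$ is bounded there too, this range contributes
$O(n^{3/2}\eps^J)$. This proves~\eqref{eq-main}. The formulas~\eqref{eq-a01} follow
from
$$
(1+2t)(\alpha-1)=1-2t+\frac{t^2}2-\frac2{1+t}.
$$
Finally, we only assumed that $c_0<\max\{\sqrt2,c_*\}$. So~\eqref{eq-first} holds
for all $c<\sqrt2$, and $c_*\geq\sqrt2$.
\end{proof}

\section{Berry-Esseen bound and enumeration, proofs of
Theorems~\ref{thm-BE} and~\ref{thm-count}}\label{sec-BE}

In this section $1/n\leq\lambda\leq c_0/\sqrt n$ with $c_0<c_*$, and we write
$\theta=n^2\lambda$. We first bound the characteristic function of $|G|$ away from
the origin.

\begin{lemma}\label{lem-smooth}
There are constants $\gamma,C>0$ such that
$|\E e^{is|G|}|\leq e^{-\gamma\theta s^2}+C/\theta$ for $|s|\leq\pi$.
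\end{lemma}

\begin{proof}
Let $H\sim G(n,\lambda)$ be independent of $(G,G^*)$, and put $G^+=G\cup H$. The
probability of a value of $(G,G^+)$ is proportional to
$\lambda^{|G^+|}(1-\lambda)^{\binom n2-|G^+|}$. So, given $G^+$, the graph $G$ is a
uniform triangle-free subgraph of $G^+$. The edges of $G^+$ that lie in no triangle
of $G^+$ then belong to $G$ with probability $1/2$, independently of each other and
of the remaining edges.

There are at least $W$ such edges, where $W$ counts the edges of $H$ that lie in no
triangle of $H\cup G^*$. Hence
$$
|\E e^{is|G|}|\leq\E|\cos(s/2)|^W\leq\E e^{-Ws^2/8}.
$$
We have $\E W\geq\binom n2\lambda(1-4\lambda^2)^n=\Omega(\theta)$. Resampling a pair
in $H$ and $G^*$ changes its state with probability at most $4\lambda$. It changes
$W$ by at most one plus twice the codegree of the pair in $H\cup G^*$. This
codegree is independent of the state of the pair and has a bounded second moment.
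The Efron-Stein inequality gives $\Var W=O(\theta)$, and Chebyshev's inequality
gives $\PP(W<\E W/2)=O(1/\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-BE}]
Let
$$
L_J(s)=n^{3/2}\sum_{j<J}a_j\bigl(x(ce^s)\bigr)\eps^j .
$$
The functions $a_j(x(\cdot))$ are analytic in a fixed complex neighborhood of
$[0,c_0]$ and vanish at $0$. So $L_J$ is analytic in a fixed disc around $0$, and
its first three derivatives are at most $C_0\theta$ in absolute value there. For $n$
large in terms of $J$, the constant $C_0$ does not depend on $J$. Also
$$
L_J''(0)=\frac{xn^{3/2}}{2(1+2x^2)}(1+O(\eps)),
$$
which is of order $\theta$.

Let $\tau=\kappa\sqrt{\log n/\theta}$ for a large constant $\kappa$, and consider
$$
f(s)=Z_n(\lambda e^s)e^{-L_J(s)}-1,\qquad|s|\leq4\tau .
$$
For real $s$, Theorem~\ref{thm-Z} with a slightly larger $c_0$ gives
$f(s)=O(\eps^{J-3})$. For complex $s$, we use
$|Z_n(\lambda e^s)|\leq Z_n(\lambda e^{\Re s})$ and Taylor's formula at $\Re s$. This
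gives
$$
|1+f(s)|\leq2\exp\bigl(L_J(\Re s)-\Re L_J(s)\bigr)\leq2n^{8C_0\kappa^2}.
$$
Apply the two-constants theorem in the upper and lower half-discs. It gives an
absolute constant $\omega>0$ such that
$$
|f(s)|\leq(C\eps^{J-3})^{\omega}\bigl(3n^{8C_0\kappa^2}\bigr)^{1-\omega}
\qquad(|s|\leq2\tau).
$$
Choosing $J$ large in terms of $\kappa$, we get $|f|\leq n^{-5}$ on this disc. Since
$1/\tau\leq n$, Cauchy's estimate shows that the first three derivatives of
$\log(1+f)$ are $O(1)$ for $|s|\leq\tau$.

Thus $\sigma^2=L_J''(0)+O(1)$, as claimed, and the third derivative of
$\log Z_n(\lambda e^s)$ is $O(\sigma^2)$ for $|s|\leq\tau$. The characteristic
function $\chi$ of $(|G|-\mu)/\sigma$ therefore satisfies
$$
|\chi(u)-e^{-u^2/2}|\leq C|u|^3e^{-u^2/2}/\sigma\qquad(|u|\leq\tau\sigma).
$$
If $\kappa$ is large enough, then Lemma~\ref{lem-smooth} gives
$|\chi(u)|\leq C/\sigma^2$ for $\tau\sigma\leq|u|\leq\pi\sigma$, and the Gaussian
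tail beyond $\tau\sigma$ is $O(\sigma^{-2})$. Hence
$$
\int_{-\pi\sigma}^{\pi\sigma}|\chi(u)-e^{-u^2/2}|\Bigl(1+\frac1{|u|}\Bigr)du=O(1/\sigma).
$$
Esseen's smoothing inequality gives the Berry-Esseen bound, and Fourier inversion
gives the local limit theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-count}]
By the implicit function theorem, the equation
$$
g\sum_{j=0}^3\varrho_j(\xi g)\eps^j=1
$$
has a solution $g=g(\xi,\eps)$ that is analytic near $[0,\xi_0]\times\{0\}$ and
satisfies $g(\xi,0)=1$. Take $x=\xi g$, so that $\lambda=(2m/n^2)\,g\,e^{x^2}$. For
large $n$, this lies in the range of Theorem~\ref{thm-BE} for some $c_0<c_*$.

By~\eqref{eq-mean}, $\mu=m+O(1)$. Moreover,
$\sigma^2=m(1+2\xi^2)^{-1}(1+O(\eps))$. As $m\geq n$, the local limit theorem gives
$$
T(n,m)=\lambda^{-m}Z_n(\lambda)\PP(|G|=m)
=\lambda^{-m}Z_n(\lambda)\sqrt{\frac{1+2\xi^2}{2\pi m}}\,(1+O(\eps)).
$$
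Theorem~\ref{thm-Z} with $J=4$ and Stirling's formula turn this into
$$
T(n,m)=\frac{(n^2/2)^m}{m!}\sqrt{1+2\xi^2}\,\exp\bigl(n^{3/2}B(\xi,\eps)+O(\eps)\bigr),
$$
where
\begin{equation}\label{eq-B}
B(\xi,\eps)=\sum_{j=0}^3a_j(\xi g)\eps^j-\frac\xi2\bigl(1+\log g+\xi^2g^2\bigr)
=:\sum_{j\geq0}b_j(\xi)\eps^j .
\end{equation}
The function $B$ is analytic, so the terms with $j\geq4$ contribute $O(\eps)$ to the
exponent. Setting $\eps=0$ gives $b_0(\xi)=-\xi^3/6$. At $\eps=0$ and $g=1$, the
derivative of the middle expression in~\eqref{eq-B} with respect to $g$ is zero.
Hence $b_1=a_1$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta. Spectral gap
estimates for interacting particle systems via a Bochner-type identity.
{\it J. Funct. Anal.} 232, 2006.

\bibitem{BHK} P. Buys, J. van den Heuvel and R.~J. Kang. Triangle-free graphs with
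the fewest independent sets. Preprint, 2025.

\bibitem{CCCYZ} X. Chen, Z. Chen, Z. Chen, Y. Yin and X. Zhang. Rapid mixing on
random regular graphs beyond uniqueness. Preprint, 2025.

\bibitem{DJPR} E. Davies, M. Jenssen, W. Perkins and B. Roberts. On the average
size of independent sets in triangle-free graphs. {\it Proc. Amer. Math. Soc.} 146,
2018.

\bibitem{DG} G. DeCamillis and P. Gao. When are random regular triangle-free graphs
bipartite? arXiv:2609.17958, 2026.

\bibitem{DE} S. Dommers and P. Eichelsbacher. Berry-Esseen bounds in the
inhomogeneous Curie-Weiss model with external field. arXiv preprint, 2018;
{\it Stochastic Process. Appl.} 130, 2020.

\bibitem{EKR} P. Erd\H{o}s, D.~J. Kleitman and B.~L. Rothschild. Asymptotic
enumeration of $K_n$-free graphs. In {\it Colloquio Internazionale sulle Teorie
Combinatorie}, Rome, 1976.

\bibitem{JLR} S. Janson, T. {\L}uczak and A. Ruci\'nski. An exponential bound for
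the probability of nonexistence of a specified subgraph in a random graph. In
{\it Random Graphs '87}, Wiley, 1990.

\bibitem{JPP} M. Jenssen, W. Perkins and A. Potukuchi. On the evolution of
structure in triangle-free graphs. Preprint, 2023.

\bibitem{JPPS1} M. Jenssen, W. Perkins, A. Potukuchi and M. Simkin. Lower tails for
triangles inside the critical window. Preprint, 2024.

\bibitem{JPPS2} M. Jenssen, W. Perkins, A. Potukuchi and M. Simkin. Sampling and
counting triangle-free graphs near the critical density. Preprint, 2024.

\bibitem{JPPS3} M. Jenssen, W. Perkins, A. Potukuchi and M. Simkin. Non-existence
probabilities and lower tails in the critical regime via Belief Propagation.
Preprint.

\bibitem{KP} M. Kwan and H.~T. Pham. Nonlinear lower-tail large deviations at
criticality. arXiv:2610.10233, 2026.

\bibitem{MNPS} F. Mousset, A. Noever, K. Panagiotou and W. Samotij. On the
probability of nonexistence in binomial subsets. {\it Ann. Probab.} 48, 2020.

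\bibitem{OPT} D. Osthus, H.~J. Pr\"omel and A. Taraz. For which densities are random
triangle-free graphs almost surely bipartite? {\it Combinatorica} 23, 2003.

\bibitem{PS} H.~J. Pr\"omel and A. Steger. On the asymptotic structure of sparse
triangle free graphs. {\it J. Graph Theory} 21, 1996.

\bibitem{RR} G. Reinert and A. R\"ollin. Multivariate normal approximation with
Stein's method of exchangeable pairs under a general linearity condition.
{\it Ann. Probab.} 37, 2009.

\bibitem{SW} D. Stark and N. Wormald. The probability of non-existence of a subgraph
in a moderately sparse random graph. {\it Combin. Probab. Comput.} 27, 2018.

\bibitem{Ste} C. Stein. {\it Approximate Computation of Expectations}. IMS, Hayward,
1986.

\bibitem{Tro} J.~A. Tropp. User-friendly tail bounds for sums of random matrices.
{\it Found. Comput. Math.} 12, 2012.

\bibitem{Wor} N.~C. Wormald. The perturbation method and triangle-free random
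graphs. {\it Random Structures Algorithms} 9, 1996.

\end{thebibliography}

\end{document}
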